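# A Folk Theorem in Strict Equilibrium under Private Monitoring

Claude

*Autonomous unpublished manuscript*

**Abstract:** We ask whether patient players can cooperate with strict incentives when (i) they observe only noisy private signals of one another's actions and (ii) they have no cheap talk, mediator, or public randomization. For three or more players and generic monitoring with enough signals, we approximate every interior feasible payoff vector above the pure minmax by a uniformly strict equilibrium in pure strategies with bounded recall. Monitoring need not be close to perfect or close to public. The same strategies remain an equilibrium after small changes in payoffs, discounting, and monitoring.

**Keywords:** Repeated Games, Private Monitoring, Strict Equilibrium, Bounded Recall.

## 1 Introduction

The theory of repeated games explains cooperation by the threat of future punishment. When monitoring is private, as when firms infer secret price cuts from their own sales, it is not clear why anyone would carry out this threat. A player who sees a bad signal may put it down to noise, and he does not know what the others have seen.

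The general folk theorems for such games, culminating in Sugaya (2011, 2022), rely on indifference. Each player is exactly indifferent between rewarding and punishing. He nevertheless randomizes, with probabilities that depend on his past signals in just the way that keeps the others indifferent. The robustness of such behavior has been questioned (Bhaskar, Mailath and Morris 2008, Pęski 2012, Heller 2017).

Folk theorems with strict incentives are known when monitoring is almost public (Mailath and Morris 2002, Hörner and Olszewski 2009, Mailath and Olszewski 2011) and when players can send public messages (McLean, Obara and Postlewaite 2023). When signals are conditionally independent and there are no messages, a strict equilibrium can only repeat static equilibria (Matsushima 1991). To our knowledge, it has been open which conclusion holds for a typical monitoring structure without communication.

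We show that the folk theorem holds when there are at least three players. Theorem 1 constructs pure strategies with bounded recall under which every one-shot deviation, at every private history, causes a loss bounded away from zero. It requires full support and two rank conditions, which are generic when players have equally many, and sufficiently many, signals. Theorem 2 shows that the same strategies survive small perturbations of the game, including private payoff shocks.

We call our strategies *Self-Auditing Strategies*. Players spend a vanishing fraction of the time computing one another's rewards. They perform every step of this computation through their stage-game actions, and they draw the randomness it needs from their signals. The computation includes a test of one randomly selected step of the previous computation. Since this test is much shorter than the computation being tested, it can be tested in turn at no further cost.

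Section 2 explains these ideas in an example. Section 3 sets up the model and Section 4 proves the two theorems. Section 5 shows that genericity cannot be dropped and that the pure minmax cannot be replaced by the mixed one. Our theorems do not cover two players. Section 6 discusses earlier work.

## 2 Example

Three partners repeatedly choose whether to work ($a_i=1$) or shirk ($a_i=0$). Partner $i$'s expected payoff is $2(a_1+a_2+a_3)-3a_i$. Shirking is dominant and yields $0$, whereas each partner gets $3$ if all work.

**Challenges with Strict Incentives:** Suppose that everyone is expected to work in the first period, and that signals are independent given actions. A partner's signal then tells him nothing about what the others did or saw. If he strictly prefers to work after a good signal, he also strictly prefers to work after a bad one. Nobody reacts to signals, so nobody works.

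**Turning Signals into Actions:** Correlation gives a player a reason to act on his signal. Suppose that, in some period, signals $y_i\in\{-1,1\}$ have distribution $(1+\mu y_1y_2y_3)/8$ with $\mu\in(0,1)$. Then
$$\mathbb E[\,y_2y_3/\mu\mid y_1]=y_1 .$$
In other words, partner 1 believes that the others jointly hold an unbiased estimate of what he saw.

Ask each partner to work in the next period if and only if $y_i=1$, and let $\tilde a_i\equiv 2a_i-1$. Suppose that his stage payoff in that period is offset by a transfer, and that he also receives $\kappa\tilde a_1\tilde a_2\tilde a_3$. His expected reward is $\kappa\mu\tilde a_iy_i$, so he strictly prefers to comply for any $\kappa>0$. He has thereby recorded his signal in an action and tossed a fair coin without being indifferent.

Binary signals are too coarse for our theorem. With richer ones, the others hold an unbiased estimate of any function of a player's actions and signals.

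**Auditing the Auditors:** Transfers are not available, so each reward must be delivered through another player's future behavior. That player has to collect information, compute the reward, and toss coins. He needs strict incentives for all of this, which calls for further rewards.

We end this regress by breaking the task into elementary steps and testing only one, selected afterwards. Each player selects a step privately, and a player's test counts only if all of his opponents select the same step. This event is rare, but patient players can make up for it by raising the stakes.

## 3 General Model

**Primitives:** There are $n\ge3$ players. Player $i$ has a finite action set $A_i$ with at least two elements, two of which we call $0$ and $1$, and a finite signal set $Y_i$. In each period $t=0,1,\dots$, players choose $a\in A$, and a signal profile $y\in Y$ is drawn with probability $\pi(y\mid a)$. We assume *full support*: $\pi(y\mid a)>0$ for all $y$ and $a$. The marginal of $\pi$ on $Y_i$ is $\pi_i$.

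Player $i$ observes only $(a_i,y_i)$ and maximizes the expectation of $(1-\delta)\sum_t\delta^tu_i(a^t)$. Let $\bar u\equiv\max_{i,a}|u_i(a)|$, and let
$$\underline v_i\equiv\min_{a_{-i}\in A_{-i}}\max_{a_i\in A_i}u_i(a),\qquad V^*\equiv\{v\in\operatorname{int}\operatorname{co}u(A):\ v_i>\underline v_i\text{ for every }i\}.$$

**Strict Incentives:** For a finite sequence $h=(a^t,y^t)_t$, let $w(h)\equiv\prod_t\pi(y^t\mid a^t)$. Given pure strategies $\sigma_{-i}$, the opponents' history $h_{-i}$ is determined by their signals. Sums over $h_{-i}$ range over the histories obtained in this way.

Let $w(h_i)\equiv\sum_{h_{-i}}w(h_i,h_{-i})$. By full support, player $i$'s only consistent belief at $h_i$ is $w(h_i,h_{-i})/w(h_i)$. This includes histories at which he has deviated.

**Definition 1.** *A pure strategy profile is a uniformly strict equilibrium if there exists $\nu>0$ such that, at every private history of every player, every one-shot deviation lowers his expected continuation payoff by at least $\nu$. It has bounded recall if there exists $T$ such that each player's action depends only on the date and on his own actions and signals in the last $T$ periods.*

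By the one-shot deviation principle, a uniformly strict equilibrium is a sequential equilibrium.

**Monitoring:** Our first assumption is a rank condition in the style of Crémer and McLean (1988). It allows the opponents of a player jointly to identify his action and his signal.

**Assumption 1.** *For every $i$ and $a_{-i}$, the vectors $\pi(y_i,\cdot\mid a_i,a_{-i})\in\mathbb R^{Y_{-i}}$, indexed by $(a_i,y_i)\in A_i\times Y_i$, are linearly independent.*

The second allows a single player to identify another's action even when a third player deviates. Let $D_i(a)$ consist of $a$ and the profiles obtained from it by changing the action of one player other than $i$.

**Assumption 2.** *For every $i$, $a$, and $a'\in D_i(a)$, the distributions $\pi_i(\cdot\mid a'')$ with $a''\in D_i(a)\cup D_i(a')$ are linearly independent.*

**Remark:** Both assumptions hold for an open set of $\pi$ of full measure if
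$$|Y_{-i}|\ge|A_i||Y_i|\quad\text{and}\quad|Y_i|\ge2\sum_{j\ne i}|A_j|\quad\text{for every }i.\tag{3.1}$$
For instance, it is enough that all players have the same number of signals and that this number is at least $2\sum_j|A_j|$.

To see this, note that each rank requirement says that some minor, which is a polynomial in $\pi$, is nonzero. It therefore suffices to meet each requirement separately at one $\pi$, which need not have full support. For Assumption 1, let $y_i$ be uniform and let $y_{-i}$ be an injective function of $(a_i,y_i)$. For Assumption 2, let the profiles in $D_i(a)\cup D_i(a')$ produce distinct values of $y_i$ with certainty.

## 4 Main Results

Theorem 1 is the folk theorem. Theorem 2 shows that its equilibria do not depend on the exact parameters of the game.

### 4.1 The Folk Theorem

**Theorem 1.** *Suppose that $n\ge3$ and that $\pi$ has full support and satisfies Assumptions 1 and 2. For every $v\in V^*$ and $\varepsilon>0$, there exists $\bar\delta<1$ such that, for every $\delta\in(\bar\delta,1)$, there is a uniformly strict equilibrium with bounded recall whose payoff is within $\varepsilon$ of $v$.*

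Our strategies depend on the date in an eventually periodic way, so they are finite automata. We establish two lemmas, define the strategies, and then verify incentives in three steps.

Fix $\eta>0$ such that $v+[-4\eta,4\eta]^n\subset\operatorname{co}u(A)$ and $v_i-4\eta>\underline v_i$ for every $i$. Player $i$'s *controller* is $c(i)\equiv i-1$, with indices taken modulo $n$. A *round* consists of $H$ consecutive periods, and a *plan* is a pure strategy for one round. The first lemma concerns payoffs only and makes no claim about incentives.

**Lemma 1.** *There exist $H$ and plans $s_i^0,s_i^1$, where $s_i^{x_i}$ starts with action $x_i$, such that for every $i$ and $x\in\{0,1\}^n$:*

1. *If $x_{c(i)}=1$, then player $i$'s expected undiscounted average payoff under $s^x\equiv(s_j^{x_j})_j$ exceeds $v_i+\eta$.*
2. *If $x_{c(i)}=0$, then this payoff is below $v_i-2\eta$ whichever plan he uses against $s^x_{-i}$.*

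*Proof.* Suppose that in each of many periods the action profile lies in a set, known to player $l$, of the form $D_l(a)\cup D_l(a')$ with $a'\in D_l(a)$. By Assumption 2, any function of the profile on this set is the expectation of a function of $y_l$. Averaging the latter gives $l$ an *estimate* of the average of the former. The errors are bounded martingale differences, so the estimate is consistent, uniformly over strategies.

Let $\ell$ be a large integer. Player $j$ *broadcasts* a bit as follows.

- He plays the bit for $\ell$ periods while the others play $0$. Every other player estimates the frequency with which $j$ played $1$.
- Player $j+1$ rounds his estimate to the nearer of $0$ and $1$ and sends the result in the same way.
- Players $j$ and $j+1$ adopt the bits they sent. Any other player adopts $0$ if his first estimate is below $1/4$, adopts $1$ if it is above $3/4$, and otherwise rounds his second estimate.

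Suppose that only player $i$ may deviate and that the others' estimation errors are below $1/8$. If $j\ne i$, all players other than $i$ adopt $j$'s bit. If $j=i$, they all adopt the bit of player $j+1$.

For each $x$, choose a list of $Q$ action profiles, with $Q$ independent of $x$. Choose it so that each player $i$'s average payoff is within $\eta/2$ of $v_i+4\eta$ if $x_{c(i)}=1$, and within $\eta/2$ of $v_i-4\eta$ otherwise. Choose $\varepsilon_0>0$ and $R$ such that $4\bar u\varepsilon_0<\eta/2$ and $2\bar u/R<\eta/2$.

Under $s^x$, each player $j$ plays $x_j$ in the first period, and then the bits $x_1,\dots,x_n$ are broadcast. This is followed by $R$ stretches. In a stretch, each profile on the list for the adopted vector is played for $\ell^2$ periods. Afterwards, player $j$ accuses $l\ne j$ if he estimates that $l$ departed from the list in more than a fraction $\varepsilon_0$ of the stretch. All $n(n-1)$ decisions are broadcast. If someone is accused by all the others, the lowest-numbered such player is *convicted*. A pure minmax profile against him is then played in all remaining stretches, and later accusations are ignored.

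As $\ell\to\infty$, the stretches take up almost all of the round. Suppose that only player $i$ may deviate. By induction over the bounded number of broadcasts and stretches, with probability tending to one, the other players agree on every broadcast and every estimate they use has error below $\min\{1/8,\varepsilon_0\}$.

On this event, no $l\neq i$ is convicted, because a player outside $\{i,l\}$ does not accuse him. If $i$ conforms, nobody is convicted, which gives part 1. Otherwise, $i$ is convicted no later than the end of the first stretch in which he departs in more than a fraction $2\varepsilon_0$ of the periods. When $x_{c(i)}=0$, his expected average payoff is therefore at most
$$v_i-4\eta+\eta/2+4\bar u\varepsilon_0+2\bar u/R+o(1)<v_i-2\eta.\qquad\blacksquare$$

Let $Z_i\equiv(A_i\times Y_i)^H$ be the set of player $i$'s histories within a round.

**Lemma 2.** *There exists $g_i:Z_i\times Z_{-i}\to\mathbb R$ such that, for every profile of opponents' plans and all $z_i,z_i'\in Z_i$,*
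$$\sum_{z_{-i}}w(z_i,z_{-i})\,g_i(z_i',z_{-i})=\mathbf 1\{z_i'=z_i\},\tag{4.1}$$
*where the sum is over the histories consistent with those plans.*

*Proof.* By Assumption 1, there is a function $\gamma_i$ such that, for all $a$, $y_i$, $a_i'$ and $y_i'$,
$$\sum_{y_{-i}}\pi(y_i,y_{-i}\mid a)\,\gamma_i(a_i',y_i';a_{-i},y_{-i})=\mathbf 1\{(a_i',y_i')=(a_i,y_i)\}.$$
Let $g_i$ be the product of $\gamma_i$ over the $H$ periods. Sum out the opponents' signals from the last period to the first. Each sum yields an indicator that does not involve $a_{-i}$, so the dependence of $a_{-i}$ on earlier signals does not matter. ∎

Given the opponents' plans and a function $F:Z_i\to\mathbb R$, define the *estimator* of $F$ by
$$\widehat F(z_{-i})\equiv\sum_{z_i'}F(z_i')\,w(z_i')\,g_i(z_i',z_{-i}).$$
Then $\mathbb E[\widehat F\mid z_i]=F(z_i)$ for every $z_i$, and $|\widehat F|$ is at most a constant times $\max|F|$.

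**Scales:** From now on, constants do not depend on $\delta$ or on the history, and $\delta$ is close to $1$. Let
$$L\equiv\Big\lceil\log^2\frac1{1-\delta}\Big\rceil,\quad b\equiv\lceil L^{1/4}\rceil,\quad m\equiv2^b,\quad M\equiv m^{2n},\quad\kappa\equiv e^{-L^{1/3}},\quad\beta\equiv\delta^H.$$
A quantity is *moderate* if its absolute value is at most $e^{O(b)}$. It is *negligible* if it is $O(e^{-c_0L})$ for some constant $c_0>0$. We use three facts:

- Every fixed power of $L$ is $o(m)$.
- A moderate quantity multiplied by $\kappa$ or by $1-\delta$ tends to zero.
- A negligible quantity remains negligible when multiplied by a moderate quantity, by $1/\kappa$, or by $1/(1-\delta)$.

**Self-Auditing Strategies:** Time is divided into blocks $k=0,1,\dots$. Each has $K\equiv N+mM$ rounds, numbered from $0$, where $N$ is determined below. The first $N$ rounds are *accounting rounds*, and the last of these is the *state round*. The remaining rounds are *play rounds*, arranged in $M$ consecutive groups of $m$.

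The bit that a player *has written* in a round is $1$ if his first action in it was $1$, and is $0$ otherwise. His *state* $x_i^k$ is the bit that he has written in the state round of block $k$.

In a play round, player $i$ starts with action $x_i^k$. He then follows $s_i^0$ or $s_i^1$, according to the bit that he has written in that round. In an accounting round, he is asked to *write* a bit, meaning that he plays it in all $H$ periods regardless of what happens during the round.

Fix a constant $\rho$ and, for each player, an injective *code* from $Z_i\cup\{0,1\}$ to $\{0,1\}^\rho$. We choose it so that the first bit of the code of $z_i$ indicates whether the first signal in $z_i$ equals a fixed $y_i^*\in Y_i$. The accounting rounds form a fixed sequence of operations of three kinds.

- A *gate* takes one round. It has at most two *inputs*, which are distinct earlier rounds of the block. Each player writes a specified Boolean function of the bits that he has written in the inputs. Different players may use different functions.
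- A *recorded gate* is a gate followed by $\rho$ rounds in which each player writes the code of his own history in the gate's round.
- A *lookup* takes $\rho$ rounds. It has a list of earlier rounds of the block, called its *label rounds*. The bits that a player has written in them form his *label*. A table, common to all players, assigns to each label an *entry*, which is either a round of the previous block or a constant $0$ or $1$. Each player writes the code of his own history in the round assigned to his label, or the code of the constant.

The first round of a recorded gate is *open*. All other rounds, including play rounds, are *sealed*. We use only sealed rounds as inputs, label rounds, and entries. Hence the signals of a sealed round affect actions in other rounds only through lookups in the next block.

An *audit* is a list of lookups with the same label rounds. Every block after block $0$ contains the following audits of the previous block.

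- The *state audit* has an empty label and one lookup, whose entry is the state round.
- For each group $\alpha=1,\dots,M$, a *play audit* has a $b$-bit label and one lookup. The label selects one of the $m$ rounds of the group.
- The *accounting audit* has a $(2n+1)b$-bit label, read as a number $r\in\{0,\dots,mM-1\}$, and $O(b)$ lookups. Their entries form the *file* of $r$.

The file starts with a bounded number of constants. They say whether $r<N$ and, if so, describe round $r$: the kind of operation containing it, its position in that operation, the number of inputs and the Boolean functions, which of the three label lengths is used, and whether it is the state round. The file then lists the inputs or label rounds of this operation, followed by the operation's own sealed rounds, omitting the state round. Unused entries are $0$.

Different audits draw on disjoint sets of rounds, and no label of an audit retrieves the same round twice.

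In block $0$, the accounting rounds are gates in which everyone writes $1$. In each later block, they proceed in six stages.

1. *Tosses.* A toss is a recorded gate in which everyone writes $0$. A player's *raw bit* is the first bit of the code that he then writes. There are $L$ tosses for each label bit of each audit.
2. *Labels.* Each set of $L$ raw bits is added modulo 2, one bit at a time, by a chain of gates. We call the sum a *coin*. The last gates of these chains are the label rounds.
3. *Lookups.* All audits are carried out.
4. *Transmissions.* For each $i$, every $j\notin\{i,c(i)\}$ sends $c(i)$ each bit that he has written in a label round or a lookup. He sends a bit by writing it in $L$ recorded gates, in which everyone else writes $0$.
5. *Further tosses.* These supply $L$ coins for each gate in stage 4 and $L$ further coins for each controller.
6. *Computation.* Using gates only, each controller forms his coins, decodes the transmissions, and computes his new state. The new states are written in the state round.

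It remains to specify stage 6. By Assumption 2, for each $i$ and each sender $j$ there are $q:Y_{c(i)}\to[0,1]$ and $\mu>0$ with the following property. If players outside $\{i,j\}$ play $0$, then for every $a_i$ the expectation of $q$ is $\frac12+\mu$ when $a_j=1$ and $\frac12-\mu$ when $a_j=0$.

For each transmission gate, the controller reads $L$ coins as a binary fraction. He registers a *vote* for $1$ if this fraction is below the value of $q$ at his first signal in the gate, and a vote for $0$ otherwise. He decodes each bit by majority, breaking ties in favor of $0$.

From the decoded bits and his own labels and lookups, he computes the ratio $|P|/\Delta$ defined next, to within $2^{-L}$. He reverses his previous state, which he reads from the state audit, if the fraction formed by his last $L$ coins is below the result. Otherwise he keeps it. Call the resulting strategy profile $\sigma$.

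**Payments:** Fix a player $i$. Throughout the rest of the proof, his opponents follow $\sigma_{-i}$. We define the payment $P$ for block $k$, which is computed in block $k+1$. Let
$$(V^k,\chi)\equiv\begin{cases}(v_i,-1)&\text{if }x^k_{c(i)}=1,\\(v_i-\eta,+1)&\text{if }x^k_{c(i)}=0,\end{cases}\qquad\quad\Delta\equiv\frac{\eta\beta^K}{1-\delta}.$$
Here $V^k$ is player $i$'s target payoff. A reversal of his controller's state is worth $\chi\Delta$ to him, so the payment must have sign $\chi$. Let $U^r$ be the sum of his stage payoffs in round $r$, discounted to the start of that round. The payment has three components.

*Compensation.* In an accounting round, the opponents play a constant profile. Given this profile, $U^r$ is a function of $z_i$. Let $\widehat U^r$ be its estimator, and fix a constant $C\ge1+\sup|\widehat U^r|$. Define $\theta$, which depends on $x^k_{c(i)}$, by
$$\chi C\sum_{r<N}\beta^r+\theta\sum_{N\le r<K}\beta^r=\frac{1-\beta^K}{1-\delta}V^k.\tag{4.2}$$
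We check below that $N=o(mM)$. Hence $K$ is moderate, $\beta^K\to1$, and $\theta-HV^k\to0$.

*Reward.* In a play round, the opponents use $s^x_{-i}$, and $x_{-i}$ can be read from their first actions. We define a function $F$ of $z_i$ for each $x_{-i}$.

If $x_{c(i)}=1$, let $J(x_i)$ be the expectation of $U^r$ under $s^x$. With $x_i$ denoting the bit written in $z_i$, set
$$F(z_i)\equiv\theta-J(x_i)-2H\bar u\cdot\#\{\text{periods in which }z_i\text{ departs from }s_i^{x_i}\}.$$

If $x_{c(i)}=0$, let $W(z)$ be the largest expectation of $U^r$ that player $i$ can obtain after a partial history $z$ of the round. Let $W(z,a_i)$ be the largest one given that his next action is $a_i$. Set
$$F(z_i)\equiv\theta-W(\varnothing)+\sum_{t}\big[W(z_i^{<t})-W(z_i^{<t},a_i^t)\big].$$
The bracketed terms are nonnegative, and they make player $i$ indifferent among all continuations.

Let $\widehat F^r$ be the estimator of $F$ in round $r$. In both cases $F$ is bounded, and Lemma 1 gives
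$$\chi F(z_i)\ge H\eta/2\quad\text{for every }z_i\in Z_i.\tag{4.3}$$
Moreover, in both cases:

> **(R)** Both $s_i^0$ and $s_i^1$ yield $\mathbb E[U^r+\widehat F^r]=\theta$. At no history within the round does a one-shot deviation from $\sigma_i$ raise the conditional expectation of $U^r+\widehat F^r$.

When $x_{c(i)}=1$, this is because a deviation either switches between the two plans in the first period or incurs the penalty $2H\bar u$, which is at least the range of $U^r$.

*Test.* For each round $r$, define a set $S$ of rounds.

- If $r$ is a play round, $S$ consists of the state round and $r$.
- If $r$ belongs to a gate or a recorded gate, $S$ consists of the inputs and the rounds of the operation up to $r$.
- If $r$ belongs to a lookup, $S$ depends on a label $\lambda$. It consists of the label rounds, the entry for $\lambda$ if that is a round, and the rounds of the lookup up to $r$.

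Let $d$ be the number of periods of round $r$ in which player $i$'s action differs from the one prescribed by $\sigma_i$. For a lookup, set $d=0$ unless his label is $\lambda$. Then $d$ is a function of his history in the rounds of $S$. Define
$$\tau^r\equiv\sum_{z'\in Z_i^S}d(z')\prod_{s\in S}g_i(z'^{\,s},z^s_{-i}).\tag{4.4}$$
For a lookup, we apply (4.4) with $\lambda$ equal to the opponents' common label, and set $\tau^r=0$ if their labels differ. The statistic $\tau^r$ is moderate for lookups and bounded otherwise.

We now combine the components. If all opponents have the same label $r<N$ in the accounting audit, let
$$X_0\equiv(mM)^{n-1}\beta^r\big(\chi C-\widehat U^r-\kappa\tau^r\big).$$
If they all select the same round $r$ in play audit $\alpha$, let
$$X_\alpha\equiv m^{n-1}\beta^r\big(\widehat F^r-\kappa\tau^r\big).$$
In all other cases these numbers are zero. The payment is
$$P\equiv\chi\max\Big\{0,\ \chi\sum_{\alpha=0}^MX_\alpha\Big\}.$$
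It is moderate, so $|P|<\Delta$. The average of $\sum_\alpha X_\alpha$ over independent uniform labels is
$$\Pi^k\equiv\sum_{r<N}\beta^r\big(\chi C-\widehat U^r-\kappa\tau^r\big)+\sum_{N\le r<K}\beta^r\big(\widehat F^r-\kappa\tau^r\big).\tag{4.5}$$

**The Number of Accounting Rounds:** We first check that the opponents' labels and lookups determine $P$. The state audit gives $\chi$, and together with play audit $\alpha$ it gives $X_\alpha$.

For $X_0$, the file of $r$ and the state audit give the opponents' histories in every round that is needed, with two exceptions: the open round of a recorded gate and the entry of a lookup. In both cases the missing history, or constant, is spelled out by the opponents' actions in the $\rho$ sealed rounds of the operation, and these rounds are in the file. In particular, computing $X_0$ does not require consulting any lookup table.

We next count gates. Since $d$ depends on each label round only through the requirement that its bit match $\lambda$, the sum (4.4) factors into $O(b)$ terms. Each term can be read from a table of bounded size. The same is true of $\widehat U^r$ and $\widehat F^r$. The factor $\beta^r$ is a product of $O(b)$ fixed numbers selected by the bits of the label.

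Thus each $X_\alpha$ takes $O(b)$ arithmetic operations, and numbers with $O(L)$ binary digits give the required accuracy. Ordinary arithmetic uses $L^{O(1)}$ gates per audit, including the final summation. Fixed numbers are supplied by gates without inputs, and a few further gates collect the $n$ new states in the state round. Coins, transmissions, and decoding also take $L^{O(1)}$ rounds per audit. Hence
$$N\le M\,L^{O(1)}=o(mM).$$
In particular, every accounting round has a label in the accounting audit.

The construction is not circular. The lookup tables and the digits of fixed numbers such as $\theta$ and $\Delta$ depend on the arrangement of the operations, but that arrangement does not depend on them.

A player's action in block $k$ depends only on his history in blocks $k-1$ and $k$, and the rule is the same for all $k\ge2$. Thus $\sigma$ has bounded recall.

In the three steps below, $h_i$ is a history at which player $i$ moves in round $r$ of block $k$. For use in Theorem 2, we condition his belief also on an arbitrary realization of the opponents' signals before block $k-1$. These signals are held fixed in all sums, including $w(h_i)$. Averaging over them gives the same bounds for his actual belief.

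**Step 1: Every Deviation Raises a Test Statistic**

**Lemma 3.** *A one-shot deviation at $h_i$ raises $\mathbb E[\tau^r\mid h_i]$ by at least $e^{-O(b)}$. The test statistic of every later round has conditional expectation zero, both under $\sigma_i$ and after the deviation.*

*Proof.* If $r$ belongs to a lookup, fix a label $\lambda$ and let $E$ be the event that all opponents have this label. This event depends only on signals in the open rounds of stage 1, which lie outside $S$. For other rounds, let $E$ be the sure event.

On $E$, and up to round $r$, no opponent's action outside $S$ depends on his signals in $S$. Indeed, the rounds of the current operation are the most recent ones. Inputs, label rounds, and the state round are sealed rounds of the current block. Finally, on $E$, the opponents retrieve the entry for $\lambda$ in no lookup other than the current one.

Let $h$ extend $h_i$ to the end of round $r$. Fix the opponents' signals outside $S$. Sum out their signals in $S$ from the last round to the first, using (4.1). This gives
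$$\sum_{h_{-i}}\mathbf 1_E\,w(h,h_{-i})\,\tau^r=d(h)\,\omega,\qquad\omega\equiv\sum\mathbf 1_E\prod_{s\notin S}w(z_i^s,z^s_{-i}),\tag{4.6}$$
where the last sum is over the opponents' signals outside $S$. The number $\omega$ does not depend on player $i$'s history in round $r$.

For a lookup, (4.6) is zero unless $\lambda$ is player $i$'s own label, so we take $\lambda$ to be that label. Then
$$\mathbb E[\tau^r\mid h_i]=\frac{\omega}{w(h_i)}\sum_hd(h),$$
where $h$ ranges over the extensions generated by his continuation strategy, one for each sequence of his remaining signals in the round. The same formula, applied at the start of any round in which he conforms, gives zero. This proves the second claim.

A one-shot deviation adds one to every $d(h)$, so it raises the expectation by at least $\omega/w(h_i)$. Summing the weight of any round in $S$ over the opponents' signals gives at most one. Therefore $\omega/w(h_i)\ge\Pr(E\mid h_i)$.

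It remains to bound this probability for a lookup. Take any sequence of opponents' signals. For each label bit of this audit and each opponent, change his first signal in the last of the $L$ tosses, if necessary, so that the bit agrees with $\lambda$. This is possible because Assumption 2 implies $|Y_j|\ge2$. Leave all other signals unchanged.

The resulting map into $E$ is at most $e^{O(b)}$-to-one. Up to $h_i$, it changes signals or actions only in those tosses, in the label rounds, and in the lookups of this audit. These amount to $O(b)$ rounds. By full support, the weight of the history changes by a factor of at most $e^{O(b)}$. Hence $\Pr(E\mid h_i)\ge e^{-O(b)}$. ∎

**Step 2: Payments Are Delivered**

Let $I^k$ indicate that $c(i)$ reverses his state between blocks $k$ and $k+1$. Let $\zeta^k\equiv\chi\Delta I^k-\Pi^k$ be the difference between the delivered payment and the intended one. The next lemma shows that this difference is negligible in expectation, and that player $i$ has almost no influence on it once the block is over.

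**Lemma 4.** *Conditional on $h_i$, and uniformly over player $i$'s continuation strategies:*

1. *The expectation of $\zeta^{k'}$ is negligible for every $k'\ge k$.*
2. *If $k\geq 1$, the expectations of $\zeta^{k-1}$ under any two continuation strategies differ by a negligible amount.*

*Proof.* We begin with the coins. In any block, condition on the full history before stage 1 and on player $i$'s history through the end of that stage. The opponents' actions in a toss depend only on their signals in that toss. Hence $w$ factors across tosses, and the tosses are conditionally independent.

Each toss has bounded length. By full support, each vector of opponents' raw bits has conditional probability at least some constant $p_0>0$. Its distribution is therefore a mixture that puts weight at least $p_0$ on the uniform distribution. The sum modulo 2 of $L$ such vectors is within $(1-p_0)^L$ of uniform in total variation.

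The number of coins is moderate. Thus the opponents' coins are jointly uniform up to a negligible error, whatever player $i$ does or observes during the stage. The same argument applies to stage 5, conditional on the full history before that stage.

Next, condition on a full history that ends after stage 1 and no later than the end of stage 4. This history determines the opponents' labels and lookups. At negligible cost, we may replace the controller's binary fractions by independent uniform numbers in $[0,1]$.

Given all earlier play and votes, each remaining vote then agrees with the transmitted bit with probability $\frac12+\mu$, whatever action player $i$ takes. The joint distribution of the votes, and hence the probability of reversal, does not depend on his continuation strategy. If no transmission has started, Hoeffding's inequality shows that all bits are decoded correctly except with negligible probability. The probability of reversal is then $|P|/\Delta$ up to a negligible error.

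Combining these observations, condition on the full history of the preceding blocks and on any history of player $i$ at the start of, or during, stage 1. Whatever he does next, the probability of reversal is negligibly far from the average of $|P|/\Delta$ over uniform labels.

This proves part 2. Both $\Pi^{k-1}$ and the sign $\chi$ for block $k-1$ are determined by the past. We have just bounded player $i$'s influence on $I^{k-1}$ in stages 1 to 4. The statement about coins bounds it in stage 5, and he has no influence after that. Multiplying by $\Delta$ preserves negligibility.

For part 1, it remains to show that, with independent uniform labels, $P-\sum_\alpha X_\alpha$ has negligible expectation. Condition on the full history before the play rounds of block $k'$ and on player $i$'s history through the end of that block. The opponents' histories in different play rounds are then independent.

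For $\alpha\ge1$, let $X_\alpha^\circ$ be $X_\alpha$ without its test term. These variables are independent and bounded by $O(m^{n-1})$. By (4.3),
$$\mathbb E[\chi X^\circ_\alpha]\ge m\beta^KH\eta/2 .$$
Moreover, $|X_\alpha-X^\circ_\alpha|=O(\kappa m^{n-1})\to0$, and $\chi X_0\ge0$ by the choice of $C$. Hoeffding's inequality gives, for some constant $c_1>0$,
$$\Pr\Big(\chi\sum_\alpha X_\alpha<0\Big)\le\exp\Big(-\frac{c_1Mm^2}{m^{2n-2}}\Big)=\exp(-c_1m^4),$$
which is negligible. Outside this event $P=\sum_\alpha X_\alpha$, and both quantities are always moderate. ∎

**Step 3: Incentives and Payoffs**

Define $\xi^r\equiv U^r-\widehat U^r$ in accounting rounds and $\xi^r\equiv U^r+\widehat F^r-\theta$ in play rounds. By (4.2) and (4.5), in every block $k'$,
$$\sum_{r'<K}\beta^{r'}(\xi^{r'}-\kappa\tau^{r'})+\zeta^{k'}=\sum_{r'<K}\beta^{r'}U^{r'}+\frac{\beta^KV^{k'+1}-V^{k'}}{1-\delta}.$$
Since $V^0=v_i$, summing over blocks shows that, along every path,
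$$\sum_t\delta^tu_i(a^t)=\frac{v_i}{1-\delta}+\sum_{k'\ge0}\beta^{k'K}\Big[\sum_{r'<K}\beta^{r'}\big(\xi^{k',r'}-\kappa\tau^{k',r'}\big)+\zeta^{k'}\Big].\tag{4.7}$$

We compare the conditional expectation of (4.7) at $h_i$ under $\sigma_i$ and under a one-shot deviation.

- The terms $\xi$ and $\tau$ of earlier rounds, and the terms $\zeta^{k'}$ with $k'\le k-2$, are determined by the past.
- In the current round, the deviation does not raise the expectation of $\xi$. In later rounds, this expectation is zero in both cases. To see this, condition on the full history before the round, and apply (R) in play rounds and the definition of $\widehat U$ in accounting rounds.
- By Lemma 4, the terms $\zeta^{k'}$ with $k'\ge k-1$ change by negligible amounts. Their discounted sum is also negligible.
- By Lemma 3, the expectation of $\kappa\tau^{k,r}$ rises by at least $\kappa e^{-O(b)}$, and the expectations of later tests do not change.

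The deviation therefore lowers player $i$'s normalized continuation payoff by at least
$$(1-\delta)\big[\kappa e^{-O(b)}-O(e^{-c_0L})\big].\tag{4.8}$$
This bound does not depend on the history, and it is positive when $\delta$ is close to $1$. Hence $\sigma$ is uniformly strict.

At the initial history, every $\xi$ and $\tau$ has expectation zero under $\sigma$, and every $\zeta$ has negligible expectation. By (4.7), player $i$'s equilibrium payoff is negligibly far from $v_i$. This proves Theorem 1. ∎

### 4.2 Robustness to Perturbations of the Game

We allow three kinds of change. Stage payoffs and monitoring may be perturbed. Players may have different discount factors. Finally, there may be *payoff shocks*: nature draws a variable $\omega$ independently of the monitoring, players receive arbitrary private information about $\omega$ over time, and a term $\phi_i^t(\omega,a^t)$ is added to player $i$'s payoff in period $t$. Shocks may be persistent and correlated across players.

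**Theorem 2.** *Fix $\delta>\bar\delta$ and the profile $\sigma$ constructed above. There exists $\varepsilon'>0$ such that $\sigma$ remains a uniformly strict equilibrium whenever stage payoffs, monitoring probabilities, and each player's discount factor are within $\varepsilon'$ of $(u,\pi,\delta)$ and all payoff shocks are at most $\varepsilon'$ in absolute value.*

*Proof.* We proved (4.8) conditional on the opponents' signals before block $k-1$. Under this conditioning, the loss from a one-shot deviation depends only on the following data:

- the player and his deviating action;
- the position in the block and $\min\{k,3\}$;
- his history in blocks $k-1$ and $k$;
- the opponents' history in block $k-2$.

There are finitely many possibilities. For each, the loss is continuous in stage payoffs, full-support monitoring probabilities, and the player's discount factor. All losses therefore exceed some $\nu'>0$ on a neighborhood of $(u,\pi,\delta)$, and so do their averages over the opponents' earlier signals.

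The opponents ignore $\omega$, so information about it does not change player $i$'s beliefs about their play. Shocks of size at most $\varepsilon'$ change each loss by at most $2\varepsilon'$. It suffices to take $\varepsilon'<\nu'/2$ small enough to stay in the neighborhood. ∎

The number $\varepsilon'$ depends on $\delta$ and may be very small.

## 5 Limits of Strict Equilibrium

We consider whether Theorem 1 can be extended to all monitoring structures and to lower payoffs.

### 5.1 Independent Signals and Two Players

Assumption 1 cannot simply be dropped, by the argument of Matsushima (1991). Suppose that signals are conditionally independent, and consider a uniformly strict equilibrium. If play before period $t$ is deterministic, a player has the same belief about his opponents' histories after all of his signal sequences. His uniquely optimal action in period $t$ is then the same after all of them. By induction, nobody's play on the equilibrium path responds to signals. By full support, deviations are never punished, so a static Nash equilibrium is played in every period.

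With two players, Assumption 1 would require $|Y_2|\ge2|Y_1|\ge4|Y_2|$, which is impossible. We do not know whether a generic folk theorem in uniformly strict equilibrium holds in that case.

### 5.2 Payoffs below the Pure Minmax

Players who use pure strategies can be unpredictable only to the extent that their signals are random. The next result uses an entropy argument of the kind developed by Neyman and Okada (2000) and Gossner and Vieille (2002).

**Proposition 1.** *Suppose that $|Y_i|\ge|A|$ for every $i$. For every $\varepsilon>0$, there is a nonempty open set of full-support monitoring structures under which, for every $\delta$, every pure-strategy Nash equilibrium gives each player $i$ at least $\underline v_i-\varepsilon$.*

Under (3.1), almost every element of this set satisfies Assumptions 1 and 2. Thus $\underline v_i$ cannot in general be replaced by the mixed minmax in Theorem 1.

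*Proof.* Write $\operatorname{Ent}$ for entropy in natural units, and fix $\nu>0$. Take $\pi$ close to a deterministic structure in which each $y_i$ is an injective function of $a$. Then $\operatorname{Ent}(\pi(\cdot\mid a))\le\nu$ for every $a$. By Fano's inequality, $\operatorname{Ent}(a\mid y_i)\le\nu$ for every distribution of $a$.

Fix pure strategies of the opponents. At each history $h_i^t$ preceding period $t$, let player $i$ play a pure best reply to a most likely $a^t_{-i}$. Since $1-p\le-\log p$, the probability that his guess is wrong is at most
$$\operatorname{Ent}(a^t_{-i}\mid h_i^t)\le\operatorname{Ent}(y_i^t\mid h_i^t)+\nu .$$
All strategies are pure, so the chain rule gives
$$\sum_{t<T}\operatorname{Ent}(y_i^t\mid h_i^t)=\operatorname{Ent}(y_i^0,\dots,y_i^{T-1})\le\operatorname{Ent}(y^0,\dots,y^{T-1})\le T\nu .$$
The average probability of a wrong guess over the first $T$ periods is thus at most $2\nu$ for every $T$. The same bound holds for the discounted average, which is a convex combination of these averages.

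A correct guess yields at least $\underline v_i$, so player $i$ obtains at least $\underline v_i-4\bar u\nu$. Choose $\nu$ such that $4\bar u\nu\le\varepsilon$. ∎

## 6 Conclusion

With three or more patient players and generic monitoring with enough signals, cooperation requires neither indifference nor communication. Correlation among private signals, even if weak, is enough to give strict incentives at every history. We close by comparing this result with earlier ones and identifying the ideas that we borrow.

The closest result without communication is Sugaya's generic folk theorem, published for two players (2022) and stated for any number of players in a working paper (2011). It builds on the belief-free equilibria of Piccione (2002) and Ely and Välimäki (2002), the review strategies of Matsushima (2004), and the block equilibria of Hörner and Olszewski (2006). All of these rest on indifference. So do the initial randomizations in the belief-based equilibria of Sekiguchi (1997) and Bhaskar and Obara (2002). Matsushima (2001) studies pure strategies in prisoner's dilemmas with conditionally independent signals, where cooperation cannot be strict. For three or more players, Theorem 1 obtains pure strategies, uniform strictness, and bounded recall together.

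The closest results with strict incentives rely on a public or almost public history. Mailath and Morris (2002, 2006) identify strictness and bounded recall as the properties that allow an equilibrium to survive almost-public perturbations. Hörner and Olszewski (2009) and Mailath and Olszewski (2011) prove folk theorems on that basis. McLean, Obara and Postlewaite (2023) prove a uniformly strict folk theorem with public messages, following the work of Compte (1998) and Kandori and Matsushima (1998) on communication. We need neither public messages nor almost-public signals. Our result is consistent with Pęski's (2012) anti-folk theorem for strategies with a finite past, which imposes a connectedness condition on monitoring that we do not impose.

Several parts of our proof come from this literature. Controllers with a good and a bad state, and block plans like those of Lemma 1, are due to Hörner and Olszewski (2006). Scoring a player against the others' correlated information goes back to Crémer and McLean (1988) and, in repeated games, to Kandori and Matsushima (1998). Pooling observations while a player is ignorant of his score follows Abreu, Milgrom and Pearce (1991) and Matsushima (2004). Sending messages through actions in a way that an interested player cannot manipulate is central to Sugaya's work. Checking a computation through a small random part of its transcript is familiar from complexity theory (Babai, Fortnow, Levin and Szegedy 1991). What we add is an audit that covers its own execution, so that every action used to provide incentives is itself strictly optimal.
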